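\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notn*}{Notation}
\newtheorem{pr}{Problem}
\newtheorem{thmA}{Theorem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Block stability and bounded distortion]{Block stability and the structure of Banach spaces of bounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the Banach spaces of bounded distortion. A basis is $K$-block stable if the norm of a sum of successive blocks is determined, up to the factor $K$, by the norms of the blocks and the intervals that support them. We prove that a Banach space has bounded distortion if and only if, for some $K$, each of its subspaces contains either $\ell_1$ or a $K$-block stable basic sequence whose span has no subspace of finite cotype. It follows that every Banach space contains a minimal subspace or an arbitrarily distortable one. The same condition describes the spaces on which approximation of operators at single vectors yields uniform approximation on a subspace, whatever the range space. The main step is that bounded distortion forces block stability. This is an infinite dimensional counterpart of the theorem of Milman and Tomczak-Jaegermann on asymptotic $\ell_p$ subspaces.
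\end{abstract}

\maketitle

\section*{introduction}

Our subject is the passage from estimates at individual vectors of a Banach space to estimates on a whole subspace. For operators on a space $X$ this was studied by S. A. Argyros, A. Georgiou, A.-R. Lagos and P. Motakis \cite{AGLM}. They start from a compact convex set $W\subset\mathcal{L}(X)$ that approximates an operator $A$ within $\e$ at each unit vector. They then ask for one $B\in W$ that approximates $A$ within $C\e$ on a subspace of finite codimension (the UALS property), or on some subspace of any given subspace (UALS-saturation). Their main theorem derives the UALS from the uniform uniqueness of joint spreading models, and it uses that the domain and the range have the same asymptotic structure. When the range is arbitrary and the approximation is known at only one vector of each subspace, the question becomes the problem of deciding which spaces have bounded distortion. We give a complete answer to that problem.

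A space $X$ has \emph{bounded distortion} if there is a $D$ such that every equivalent norm on a subspace of $X$ varies by a factor of at most $D$ on the unit sphere of a further subspace. By R. C. James' theorem \cite{J}, $c_0$ and $\ell_1$ have this property. At the other extreme lie the arbitrarily distortable spaces. The first of these is due to Th. Schlumprecht \cite{S}, and E. Odell and Th. Schlumprecht \cite{OS} showed that $\ell_p$, $1<p<\infty$, is among them. Every space has a subspace of one of the two kinds \cite{OTW}.

There are three classical restrictions on a space of bounded distortion. It contains an asymptotic $\ell_p$ or $c_0$ subspace, by V. D. Milman and N. Tomczak-Jaegermann \cite{MT}. It contains an unconditional basic sequence, by N. Tomczak-Jaegermann \cite{T}. Finally, it contains the spaces $\ell_1^n$ uniformly, by \cite{T} and a theorem of B. Maurey \cite{M}. These are necessary conditions only. The problem of which spaces have bounded distortion is discussed in \cite{MT}, \cite{OTW} and \cite{DLT}. Its answer involves the following notion. A basis is \emph{$K$-block stable} if
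\[
\Big\|\sum_{j=1}^m x_j\Big\|\le K\Big\|\sum_{j=1}^m y_j\Big\|
\]
whenever $I_1<\dots<I_m$ are intervals, $x_j$ and $y_j$ are supported in $I_j$, and $\|x_j\|\le\|y_j\|$. Uniqueness of joint spreading models compares finitely many blocks in the limit. Block stability asks for the same comparison for all lengths, with no passage to a limit.

\begin{thmA}\label{main}
A Banach space $X$ has bounded distortion if and only if there exists $K$ such that every subspace of $X$ contains either an isomorphic copy of $\ell_1$, or a $K$-block stable basic sequence whose closed span has no subspace of finite cotype.
\end{thmA}

A space is \emph{minimal} if it embeds into each of its subspaces. The spaces appearing in Theorem \ref{main} are minimal, and we obtain the following dichotomy.

\begin{thmA}\label{dichotomy}
Every subspace of a space of bounded distortion contains a minimal subspace. Hence every Banach space contains a minimal subspace or an arbitrarily distortable subspace.
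\end{thmA}

Thus the existence of arbitrarily distortable subspaces in hereditarily indecomposable spaces \cite{T} extends to all spaces without minimal subspaces, which are the spaces classified by V. Ferenczi and C. Rosendal \cite{FR1}.

There are five sections. The first one contains the definitions and the known results that we use. The second one contains the central step.

\begin{thmA}\label{stable}
If $X$ has a $1$-unconditional basis and $D$-bounded distortion, then some normalized block sequence of the basis is $226D^2$-block stable.
\end{thmA}

The argument of \cite{MT} treats a fixed number of vectors with fixed coefficients. A counterexample to block stability may have any length, and each of its coefficients may depend on all the earlier vectors. To deal with this we let many counterexamples grow along one and the same vector. At every step each of them branches. Half of the weight goes to a continuation that norms the vector, and half goes to continuations whose average dominates it. The resulting lower and upper estimates are incompatible.

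In the third and fourth sections we determine which block stable spaces have bounded distortion. Apart from $\ell_1$, this is decided by cotype.

\begin{thmA}\label{cotype}
Let $X$ be a Banach space with a block stable basis.
\begin{enumerate}
\item[(i)] If no subspace of $X$ has finite cotype, then $X$ has bounded distortion and is minimal.
\item[(ii)] If $X$ has finite cotype and does not contain $\ell_1$, then $X$ is arbitrarily distortable.
\end{enumerate}
\end{thmA}

In the fifth section we deduce Theorems \ref{main} and \ref{dichotomy} and return to operators. The spaces of Theorem \ref{main} are exactly those that satisfy a form of UALS-saturation for all range spaces (Proposition \ref{operators}).

Several ideas are borrowed. The forcing in Section 2 is modeled on the Ramsey theorem of W. T. Gowers \cite{G}, in the form given by C. Rosendal \cite{R}. In Section 3 we add all possible answers of a player into a single vector, as D. Freeman, E. Odell, B. Sari and B. Zheng \cite{FOSZ} do for $c_0$ asymptotic models. The proof of minimality follows P. G. Casazza, W. B. Johnson and L. Tzafriri \cite{CJT}. The vectors of Section 4 are built from sums of rapidly increasing lengths, as in \cite{S}.

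\section{Distortion and Block Stable Bases}

We fix our terminology and list the results that will be quoted later.

\begin{notn*}
All spaces are real and infinite dimensional, subspaces are closed and infinite dimensional, and bases are normalized. Given a basis $(e_n)_n$, vectors and functionals are identified with their coordinate sequences. We write $Ex$ for the restriction of $x$ to $E\subset\N$. The relations $x<y$ and $n<x$ refer to supports, and they hold trivially for the zero vector. The modulus $|x|$ and the relation $x\le y$ are taken coordinatewise. A \emph{block subspace} is the linear span, without closure, of a normalized block sequence. Its \emph{tails} are obtained by omitting finitely many initial terms. For block subspaces, $Z\prec Y$ means $Z\subset Y$.
\end{notn*}

\begin{dfn}
A space $X$ has \emph{$D$-bounded distortion} if, for every subspace $Y$ and every equivalent norm $p$ on $Y$, there is a subspace $Z$ of $Y$ with $p(u)\le Dp(v)$ for all $u,v\in S_Z$. It is \emph{arbitrarily distortable} if, for every $D$, there is an equivalent norm $p$ on $X$ for which no subspace $Z$ satisfies this inequality.
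\end{dfn}

Block stability was defined in the introduction. It was established for Tsirelson's space in \cite{CJT}, and we take the name from \cite{OSZ}.

\begin{rem}\label{basic}
\begin{enumerate}
\item[(i)] A $K$-block stable basis is $K$-unconditional, and its normalized block sequences are $K$-block stable.
\item[(ii)] Passing to a $C$-equivalent norm multiplies $D$ by at most $C$ and $K$ by at most $C^2$. In particular, a $K$-block stable basis is $1$-unconditional and $K^3$-block stable in a $K$-equivalent norm.
\item[(iii)] If a basis is $1$-unconditional and $K$-block stable, then so is its biorthogonal sequence. Indeed, let $f_j,g_j$ be supported in $I_j$ with $\|f_j\|\le\|g_j\|$, and let $\|x\|=1$. Choose $x_j$ supported in $I_j$ with $\|x_j\|=\|I_jx\|$ and $g_j(x_j)=\|g_j\|\|x_j\|$. Then $\sum_jf_j(x)\le(\sum_jg_j)(\sum_jx_j)\le K\|\sum_jg_j\|$.
\end{enumerate}
\end{rem}

\begin{thm}\label{known}
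The following results are known.
\begin{enumerate}
\item[(i)] A space isomorphic to $\ell_1$ has $D$-bounded distortion for every $D>1$ \cite{J}.
\item[(ii)] A space of bounded distortion contains an unconditional basic sequence \cite{T}.
\item[(iii)] Every space contains an arbitrarily distortable subspace or a subspace of bounded distortion \cite[Proposition 2.5]{OTW}.
\item[(iv)] An unconditional basis of a space not containing $\ell_1$ is shrinking, and its biorthogonal sequence is boundedly complete \cite[Sections 1.b and 1.c]{LT1}.
\item[(v)] Let $X$ have a $1$-unconditional basis. If $X$ has finite cotype, then it satisfies a lower $q$-estimate for disjointly supported vectors, for some $q<\infty$. Otherwise, for all $n$ and $\e>0$, it contains disjointly and finitely supported vectors that are $(1+\e)$-equivalent to the basis of $\ell_\infty^n$ \cite[Section 1.f]{LT2}.
\end{enumerate}
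\end{thm}

\begin{lem}\label{seminorm}
Let $X$ have $D$-bounded distortion, let $p$ be a continuous seminorm on $X$ and let $\e>0$. Every subspace $Y$ contains a subspace $Z$ with $p(u)\le Dp(v)+\e$ for all unit vectors $u,v\in Z$. If $X$ has a basis, the same holds for block subspaces.
\end{lem}

\begin{proof}
Apply the definition to $p+\eta\|\cdot\|$ for a small $\eta>0$. For the last statement, use that $p$ is Lipschitz and that every subspace of $\overline Y$ contains an arbitrarily small perturbation of a block subspace of $Y$.
\end{proof}

\begin{rem}\label{rank}
Twice we shall define a set as the smallest one that contains some initial elements and is closed under some rules. Such a set is reached by transfinite recursion, and the \emph{rank} of an element is the stage at which it enters. Every element other than the initial ones is obtained by a rule from elements of smaller rank. Suppose that a finite family of ranked objects is modified repeatedly, and that each time one object is deleted or replaced by finitely many objects of smaller rank. By K\"onig's lemma, this can happen only finitely many times.
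\end{rem}

\section{Bounded Distortion Forces Block Stability}

In this section we prove Theorem \ref{stable}, so $X$ has a $1$-unconditional basis and $D$-bounded distortion. We first show that either some block sequence is block stable, or a counterexample can be built step by step inside arbitrarily prescribed block subspaces. We then rule out the second possibility.

\subsection{The Forcing Argument}
Put $\lambda=224D^2$. Let $Q$ be the countable set of finitely supported sequences $h\ge0$ with $h(n)\in4^{-n}\Z$ for all $n$.

\begin{dfn}
A \emph{state} is a triple $s=(F,G,a)$, where $F,G\in Q$, $\|F\|_{X^*}\le1$, $\|G\|_X\le3$ and $a\ge0$ is a dyadic rational. It is \emph{terminal} if $a\ge\lambda$. A \emph{label} is a pair $(\alpha,\gamma)$ of dyadic rationals with $0<\alpha\le1$ and $0\le\gamma\le1$. A block subspace $Z$ \emph{leads} from $s$ to a state $(F+f,G+g,a+\gamma)$ with label $(\alpha,\gamma)$ if $f,g\in Q$ and there are $x,y\in Z$ such that
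\begin{equation}\label{witness}
\|x\|\le\alpha\le\|y\|,\qquad f(|x|)\ge\gamma,\qquad |y|\le g.
\end{equation}
For a block subspace $Y$, let $\A(Y)$ be the smallest set of states that contains the terminal ones and is closed under the following rule. If there is a label with which every $Z\prec Y$ leads from $s$ to some element of $\A(Y)$, then $s\in\A(Y)$.
\end{dfn}

\begin{lem}
There is a block subspace $Y$ such that $\A(Z)=\A(Y)$ for all $Z\prec Y$.
\end{lem}

\begin{proof}
If a tail of $Y'$ is contained in $Y$, then every $Z\prec Y'$ has a tail contained in $Y$. So $\A(Y')$ is closed under the rule that defines $\A(Y)$, and $\A(Y)\subset\A(Y')$. In particular, $\A(Y)$ does not change when $Y$ is replaced by a tail.

Enumerate the states as $(s_n)_n$. Choose $Y_1\succ Y_2\succ\cdots$ so that either $s_n\in\A(Y_n)$, or $s_n\notin\A(Z)$ for all $Z\prec Y_n$. The span $Y$ of a normalized block sequence $(y_n)_n$ with $y_n\in Y_n$ has the required property.
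\end{proof}

We fix such a $Y$ and write $\A=\A(Y)$ and $s_0=(0,0,0)$.

\begin{prop}\label{reject}
If $s_0\notin\A$, then $Y$ contains a normalized block sequence that is $(\lambda+2)$-block stable.
\end{prop}

\begin{proof}
Let $s\notin\A$, fix a label, and let $Y'\prec Y$. Since $s\notin\A(Y')=\A$, some $Z\prec Y'$ does not lead from $s$ into $\A$ with this label. The same is then true of every block subspace of $Z$. We may therefore choose inductively $Y\succ Z_1\succ Z_2\succ\cdots$ and a normalized block sequence $(z_n)_n$, with $z_n\in Z_n$, such that the following holds. Whenever $s=(F,G,a)\notin\A$, the supports of $F$ and $G$ lie in $\bigcup_{i<n}\supp z_i$, and $a,\alpha,\gamma\in2^{-n}\Z$, the space $Z_n$ does not lead from $s$ into $\A$ with label $(\alpha,\gamma)$. Each step involves only finitely many states and labels, because $a<\lambda$.

Let $I_1<\dots<I_m$ be intervals and let $x_j,y_j\in\mathrm{span}\{z_n:n\in I_j\}$ satisfy $\|x_j\|\le\|y_j\|$ and $\|\sum_jy_j\|=1$. We may assume that all $y_j\ne0$. Put $x=\sum_jx_j$ and choose $f\ge0$ with $\|f\|=1$ and $f(|x|)=\|x\|$. We round these data as follows.
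\begin{enumerate}
\item[(a)] $\alpha_j$ is $\|y_j\|$ rounded up to $2^{-j}\Z$, and $y_j'=\alpha_jy_j/\|y_j\|$.
\item[(b)] $g_j$ is the least element of $Q$ above $|y_j'|$.
\item[(c)] $f_j$ is the largest element of $Q$ below the restriction of $f$ to $\supp x_j$.
\item[(d)] $\gamma_j$ is $f_j(|x_j|)$ rounded down to $2^{-j}\Z$.
\end{enumerate}
The coordinates of $x$ are at most $1$ in modulus. Hence
\[
\Big\|\sum_jf_j\Big\|\le1,\qquad\Big\|\sum_jg_j\Big\|\le1+1+\frac13,\qquad\sum_j\gamma_j\ge\|x\|-\frac13-1.
\]
So $t_j=\sum_{i\le j}(f_i,g_i,\gamma_i)$ is a state for $0\le j\le m$, and $t_0=s_0$. The vectors $x_j,y_j'$ show that $Z_{\min I_j}$ leads from $t_{j-1}$ to $t_j$ with label $(\alpha_j,\gamma_j)$. As $\min I_j\ge j$, induction gives $t_j\notin\A$ for all $j$. Thus $t_m$ is not terminal, and $\|x\|\le\lambda+2$.
\end{proof}

\subsection{Growing Many Counterexamples Along One Vector}
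Let $s=(F,G,a)\in\A$ be non-terminal. Fix a label $(\alpha_s,\gamma_s)$ with which every $Z\prec Y$ leads from $s$ to an element of $\A$ of smaller rank. Let $M_s$ be the set of all $(f,g)\in Q^2$ such that $(F+f,G+g,a+\gamma_s)$ is an element of $\A$ of smaller rank than $s$. We also fix numbers $\e_s>0$ with $\sum_s\e_s\le1$. The next lemma is the only place in this section where bounded distortion is used.

\begin{lem}\label{mix}
Let $s\in\A$ be non-terminal and $Y'\prec Y$. There is $Z_s\prec Y'$ with the following property. For every $v\in Z_s$ with $\|v\|=\alpha_s$ there are finitely many $(f_k,g_k)\in M_s$, numbers $c_k>0$ with $\sum_kc_k=1$, and $r\ge0$ with $\|r\|\le\e_s$, such that
\begin{equation}\label{twoest}
\gamma_s\le4D\sum_kc_kf_k(|v|)\qquad\text{and}\qquad|v|\le4D\sum_kc_kg_k+r.
\end{equation}
\end{lem}

\begin{proof}
Consider the continuous seminorms
\begin{align*}
p(v)&=\sup\{f(|v|):(f,g)\in M_s\},\\
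p'(v)&=\inf\Big\{\sum_kd_k+\frac{2D}{\e_s}\|r\|:\ |v|\le\sum_kd_kg_k+r\Big\}.
\end{align*}
The infimum is taken over finite sums with $d_k\ge0$ and $(f_k,g_k)\in M_s$, and over $r\ge0$. By \eqref{witness}, every $Z\prec Y$ contains a vector of norm $\alpha_s$ at which $p\ge\gamma_s$, and a vector of norm $\alpha_s$ at which $p'\le1$. Apply Lemma \ref{seminorm} to $p$ and then to $p'$, with $\e$ small. We obtain $Z_s\prec Y'$ such that every $v\in Z_s$ of norm $\alpha_s$ satisfies $p'(v)<2D$ and, if $\gamma_s>0$, also $p(v)>\gamma_s/2D$.

For such a $v$ there is $(f_0,g_0)\in M_s$ with $f_0(|v|)\ge\gamma_s/2D$. There are also $(f_k,g_k)\in M_s$ and $d_k>0$, for $1\le k\le n$, such that $|v|\le\sum_{k\ge1}d_kg_k+r$ with $\|r\|\le\e_s$ and $\sum_{k\ge1}d_k<2D$. Adding one more term, we may assume that $\sum_{k\ge1}d_k=2D$. Set $c_0=1/2$ and $c_k=d_k/4D$ for $k\ge1$.
\end{proof}

\begin{prop}\label{race}
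The state $s_0$ does not belong to $\A$.
\end{prop}

\begin{proof}
Suppose that $s_0\in\A$. There are countably many states, so we may choose the spaces $Z_s$ of Lemma \ref{mix} to form a decreasing sequence.

We describe a process that modifies a vector $w\in Y$ and a finite family of \emph{branches}. A branch $b$ carries a weight $\pi_b>0$, a state $s_b=(F_b,G_b,a_b)\in\A$, a restriction $v_b$ of $w$, and a vector $r_b\ge0$. The weights add up to $1$. A branch is \emph{active} if $s_b$ is not terminal. For an active branch we require $v_b\in Z_{s_b}$ and $\|v_b\|\le\alpha_{s_b}$, and for the other branches $v_b=0$. We start with $w=0$ and one branch, with state $s_0$ and $v_b=r_b=0$. As long as the active branches have total weight at least $1/2$, we perform the following two steps.

\emph{Step 1.} Choose a unit vector $z>w$ that lies in $Z_{s_b}$ for every active $b$. Let $\delta\ge0$ be the largest number such that $\|v_b+\delta z\|\le\alpha_{s_b}$ for every active $b$. Add $\delta z$ to $w$, and to $v_b$ for every active $b$.

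\emph{Step 2.} Now some active $b$ satisfies $\|v_b\|=\alpha_{s_b}$. Apply Lemma \ref{mix} to $v=v_b$, and replace $b$ by one new branch for each $k$. The $k$-th new branch has weight $\pi_bc_k$ and state $(F_b+f_k,G_b+g_k,a_b+\gamma_{s_b})$. Its two vectors are $0$ and $r_b+r$.

\medskip
\emph{\underline{Claim}}: Throughout the process,
\begin{align}
\tfrac12|w|&\le\sum_b\pi_b\big(4DG_b+|v_b|+r_b\big),\label{upper}\\
\sum_b\pi_ba_b&\le4D\sum_b\pi_bF_b(|w|).\label{lower}
\end{align}

\emph{Proof of Claim.} Both inequalities hold at the start. Step 1 adds $\delta|z|/2$ to the left side of \eqref{upper}, and it adds at least as much to the right side because the active weight is at least $1/2$. It preserves \eqref{lower} because $F_b\ge0$. Step 2 changes the right side of \eqref{upper} by
\[
\pi_b\Big(4D\sum_kc_kg_k+r-|v_b|\Big),
\]
which is nonnegative by \eqref{twoest}. It adds $\pi_b\gamma_{s_b}$ to the left side of \eqref{lower} and $4D\pi_b\sum_kc_kf_k(|w|)$ to the right side. Since $|v_b|\le|w|$, inequality \eqref{twoest} shows that \eqref{lower} is preserved. This proves the claim.

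\medskip
By Remark \ref{rank} the process stops. At that moment the branches with terminal states have total weight greater than $1/2$, and \eqref{lower} gives $\lambda/2<4D\|w\|$. The ancestors of a branch have distinct states, so $\|r_b\|\le\sum_s\e_s\le1$. Hence \eqref{upper} gives $\|w\|\le2(12D+2)\le28D$. We conclude that $\lambda<224D^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Combine Propositions \ref{reject} and \ref{race}, and note that $\lambda+2\le226D^2$.
\end{proof}

\section{Block Stable Spaces Without Cotype}

Here we prove Theorem \ref{cotype}(i). In view of Remark \ref{basic}(ii), we assume throughout the section that the basis $(e_n)_n$ of $X$ is $1$-unconditional and $K$-block stable, and that no subspace of $X$ has finite cotype. These assumptions pass to normalized block sequences. Since $\ell_1$ has finite cotype, the basis is shrinking.

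\subsection{Stabilization of Equivalent Norms}
We aim at the following statement.

\begin{prop}\label{alternative}
Let $p$ be an equivalent norm on $X$ for which $(e_n)_n$ has basis constant at most $2$. Then there is a block subspace on which $p\le4\|\cdot\|$, or one on which $p\ge\|\cdot\|/(15K^3)$.
\end{prop}

Put $L=5K^4$. Choose $\eta>0$ so that $\|x\|\le3K\eta$ implies $\max\{\|x\|,p(x)\}\le1/6$. Let $\Delta_j$ be a finite $\eta2^{-j}$-net of $[-L,L]$ containing $0$, and put $\Pi_i=\Delta_1\times\dots\times\Delta_i$.

\begin{dfn}
A \emph{position} is a pair $(w,r)$ of finitely supported vectors with $p(w+r)\le1$. It is \emph{final} if $\|w\|\ge1$. Let $\mathcal B$ be the smallest set of positions that contains the final ones and contains a position $(w,r)$ in each of the following cases.
\begin{enumerate}
\item[(R1)] For every $n$ there is a finitely supported $u>n$ with $\|u\|\le L$ and $(w,r+u)\in\mathcal B$.
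\item[(R2)] There are $\alpha>0$ and $n$ such that $(w+v,r)\in\mathcal B$ for every finitely supported $v>n$ with $\|v\|=\alpha$.
\end{enumerate}
\end{dfn}

The second coordinate of a position allows us to treat norms $p$ that are far from unconditional. Proposition \ref{alternative} follows from the next two lemmas.

\begin{lem}
If $(0,0)\in\mathcal B$, then $p\le4\|\cdot\|$ on some block subspace.
\end{lem}

\begin{proof}
For each non-final $s\in\mathcal B$ fix one rule by which $s$ is obtained from positions of smaller rank. Accordingly we call $s$ of the first or of the second kind. In the second case, denote the parameters by $\alpha_s$ and $n_s$.

Let $x$ be finitely supported with $\|x\|<1$. A \emph{team} for $x$ is a finite family of members $b$, each with a weight $\pi_b>0$, a position $s_b=(w_b,r_b)\in\mathcal B$ and a vector $v_b$, such that
\begin{enumerate}
\item[(a)] $\sum_b\pi_b=1$ and $p(\sum_b\pi_br_b)<1/2$,
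\item[(b)] $x=w_b+v_b$ and $w_b<v_b$, and
\item[(c)] either $v_b=0$, or $s_b$ is of the second kind, $v_b>n_{s_b}$ and $\|v_b\|\le\alpha_{s_b}$.
\end{enumerate}
By (b), no $s_b$ is final. If $v_b\ne0$, then $x+r_b$ lies on the segment from $w_b+r_b$ to $w_b+r_b+\alpha_{s_b}v_b/\|v_b\|$, and $p\le1$ at both ends. So $p(x+r_b)\le1$ for every $b$, and (a) shows that
\begin{equation}\label{team}
p(x)\le3/2\quad\text{whenever $x$ has a team.}
\end{equation}

Call a team \emph{ready} if every $s_b$ is of the second kind and $\|v_b\|<\alpha_{s_b}$. Any team can be made ready by the following replacements. If $s_b$ is of the second kind and $\|v_b\|=\alpha_{s_b}$, replace $s_b$ by $(w_b+v_b,r_b)$ and $v_b$ by $0$. If $s_b$ is of the first kind, then (R1) provides a bounded block sequence $(u_k)_k$ such that each $(w_b,r_b+u_k)$ has smaller rank. This sequence is weakly null, so it has convex combinations $\sum_kc_ku_k$ of arbitrarily small norm. Replace $b$ by members with weights $\pi_bc_k$, positions $(w_b,r_b+u_k)$ and zero vectors, choosing the combination so that (a) is preserved. By Remark \ref{rank}, the team is ready after finitely many replacements.

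We construct a normalized block sequence $(z_i)_i$ such that, for every $i$ and $\beta\in\Pi_i$, the vector $x_\beta=\sum_{j\le i}\beta_jz_j$ has a team provided that $\|x_\beta\|<1$. The zero vector has a team because $(0,0)\in\mathcal B$. Suppose that $z_1,\dots,z_{i-1}$ have been chosen. Starting from $z=0$, we enlarge a vector $z$ while keeping a ready team for $\sum_{j<i}\beta_jz_j+\beta_iz$, for every $\beta\in\Pi_i$ for which this vector has norm less than $1$.

Suppose that $\|z\|<1$. Choose $n$ beyond the supports of $z_1,\dots,z_{i-1},z$ and beyond all the current numbers $n_{s_b}$. Let $\delta$ be the largest number such that $\|z+\delta e_n\|\le1$ and $\|v_b+\beta_i\delta e_n\|\le\alpha_{s_b}$ for each $\beta$ and each member $b$ of its team. Add $\delta e_n$ to $z$ and $\beta_i\delta e_n$ to these $v_b$. Discard the teams whose vector now has norm at least $1$, and make the others ready. If $\|z\|$ is still less than $1$, then some $\|v_b\|$ reached $\alpha_{s_b}$, so some member was deleted or replaced. By Remark \ref{rank} we reach $\|z\|=1$ in finitely many steps, and we set $z_i=z$.

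Finally, let $x$ be in the span of $(z_i)_i$ with $\|x\|=1/2$. There is $\beta$ with $\|x-x_\beta\|\le\eta$. Then $\|x_\beta\|<1$, and \eqref{team} gives $p(x)\le3/2+1/6\le2$.
\end{proof}

\begin{lem}
If $(0,0)\notin\mathcal B$, then $p\ge\|\cdot\|/(15K^3)$ on some block subspace.
\end{lem}

\begin{proof}
Call a pair \emph{free} if it is a position outside $\mathcal B$. Both (R1) and (R2) fail at a free pair. We can therefore choose inductively finite intervals $I_1<I_2<\cdots$ and nonempty finite sets $V_j$ of unit vectors supported in $I_j$ with the following property. Let $(w,r)$ be any free pair whose two coordinates are of the form $\sum_{i<j}d_iv_i$ with $d_i\in\Delta_i$ and $v_i\in V_i$. Then
\begin{enumerate}
\item[(a)] $(w,r+u)\notin\mathcal B$ for every $u$ supported in $I_j$ with $\|u\|\le L$, and
\item[(b)] for every $d\in\Delta_j$ there is $v\in V_j$ with $(w+dv,r)\notin\mathcal B$.
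\end{enumerate}
Only finitely many pairs are involved at each step.

Pick $k_j\in I_j$ and apply Theorem \ref{known}(v) to the tails of $(e_{k_j})_j$. We obtain finite sets $J_1<J_2<\cdots$, partitions $J_i=\bigcup_{\beta\in\Pi_i}J_\beta$, and scalars $c_j\in[-1,1]$ such that
\begin{equation}\label{linfty}
\Big\|\sum_{j\in J_\beta}c_je_{k_j}\Big\|=1\quad(\beta\in\Pi_i),\qquad\Big\|\sum_{j\in J_i}c_je_{k_j}\Big\|\le2.
\end{equation}
Let $\beta\in\Pi_m$. For $i\le m$ and $j\in J_i$, let $d_j(\beta)$ be the point of $\Delta_j$ nearest to $\beta_ic_j$, the smaller one in case of a tie. We say that $\beta$ \emph{owns} $j$ if $j\in J_{\beta|i}$, where $\beta|i=(\beta_1,\dots,\beta_i)$.

We choose $v_j\in V_j$, for $j\in\bigcup_iJ_i$, by induction. Let $j\in J_\beta$. Let $w$ be the sum of the terms $d_l(\beta)v_l$ over the earlier indices $l\in\bigcup_iJ_i$ owned by $\beta$, and let $r$ be their sum over the other earlier indices. If $(w,r)$ is free, choose $v_j$ by (b) with $d=d_j(\beta)$. Otherwise choose it arbitrarily. Put
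\[
z_i=\sum_{j\in J_i}c_jv_j,\qquad u_\beta=\sum_{j\in J_\beta}c_jv_j.
\]
By \eqref{linfty} and block stability, $1/K\le\|u_\beta\|\le\|z_i\|\le2K$ for $\beta\in\Pi_i$.

Let $x=\sum_{i\le m}b_iz_i$ with $\|x\|=5K^3$. Then $|b_i|\le L$, so there is $\beta\in\Pi_m$ with $|b_i-\beta_i|\le\eta2^{-i}$ for all $i$. The vector
\[
x'=\sum_{i\le m}\sum_{j\in J_i}d_j(\beta)v_j
\]
satisfies $\|x-x'\|\le3K\eta$. Write $x'=w+r$, where $w$ consists of the terms owned by $\beta$. Block stability gives
\[
4K^3\le\Big\|\sum_{i\le m}\beta_iz_i\Big\|\le2K^3\Big\|\sum_{i\le m}\beta_iu_{\beta|i}\Big\|\le2K^3(\|w\|+\eta),
\]
and hence $\|w\|\ge1$.

Suppose that $p\le1$ at every partial sum of $x'$. Splitting each partial sum into its owned and its remaining terms, we get a sequence of positions that starts at $(0,0)$. By (a) and the choice of the $v_j$, all of them are free. This is impossible, since the last one is $(w,r)$, which is final. So $p>1$ at some partial sum. Hence $p(x')>1/2$ and $p(x)>1/3=\|x\|/(15K^3)$.
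\end{proof}

\begin{thm}\label{bounded}
The space $X$ has $125K^3$-bounded distortion.
\end{thm}

\begin{proof}
By a perturbation argument, it suffices to stabilize an equivalent norm $p$ on a block subspace $Y$ within the factor $124K^3$. For $Z\prec Y$ let $m(Z)$ be the infimum of $p$ on the unit sphere of $Z$. Choose $Y_1\prec Y$ with $m(Z)\le2m(Y_1)$ for all $Z\prec Y$. The basis of $Y_1$ is weakly null, so after passing to a subsequence we may assume that its basis constant for $p$ is at most $2$. Scale $p$ so that $m(Y_1)=1/(31K^3)$, and apply Proposition \ref{alternative} to $\overline{Y_1}$. The second alternative contradicts the choice of $Y_1$. So $1/(31K^3)\le p\le4$ on the unit sphere of some $Z\prec Y_1$.
\end{proof}

\subsection{Minimality}
The next proposition completes the proof of Theorem \ref{cotype}(i).

\begin{prop}\label{minimal}
The space $X$ is minimal.
\end{prop}

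\begin{proof}
It suffices to embed $X$ into the closure of a block subspace $Y$. By Theorem \ref{known}(v), every finite dimensional space $2$-embeds into every tail of $Y$. We can thus partition $\N$ into finite intervals $I_1<I_2<\cdots$ and find linear maps $T_j$, from $\mathrm{span}\{e_n:n\in I_j\}$ into the vectors of $Y$ supported in $I_{j+1}$, with $\|x\|\le\|T_jx\|\le2\|x\|$. For finitely supported $x$ put $Tx=\sum_jT_jI_jx$.

Write $x=x_0+x_1$, according to the parity of $j$. The intervals $I_j\cup I_{j+1}$ with $j$ of a fixed parity are successive, so $\|x_i\|/K\le\|Tx_i\|\le2K\|x_i\|$ for $i=0,1$. The vectors $Tx_0$ and $Tx_1$ are disjointly supported. Hence $\|x\|/2K\le\|Tx\|\le4K\|x\|$.
\end{proof}

\section{Block Stable Spaces With Finite Cotype}

We now prove Theorem \ref{cotype}(ii). To each coordinate of a functional we attach the orbit of a contraction of the half-line. Block stability shows that two overlapping functionals have nearby orbits at most of their common coordinates. On the other hand, every block subspace contains a vector normed by a functional whose orbits pass through a prescribed interval.

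Let $X$ be as in Theorem \ref{cotype}(ii). Renorm it so that its basis is $1$-unconditional, and take $q$ from Theorem \ref{known}(v). Then replace $\|x\|$ by the supremum of $(\sum_i\|E_ix\|^q)^{1/q}$ over all families of disjoint sets. The basis is now $1$-unconditional and $K$-block stable for some $K$, and $\|x\|^q+\|y\|^q\le\|x+y\|^q$ for disjointly supported $x$ and $y$.

Let $y$ be a unit vector of a linear subspace $Z$, and let $g$ be a functional with $g(y)=\|g|_Z\|>0$. If $y'\in Z$ is a restriction of $y$, then $\theta=g(y')/g(y)$ lies in $[0,1]$ and $\|y-y'\|\ge1-\theta$. Therefore
\begin{equation}\label{concave}
\|y'\|^q\le1-(1-\theta)^q\le q\,\frac{g(y')}{g(y)}.
\end{equation}

\subsection{Orbits}
Let $P$ be the set of finitely supported $f\ge0$ in the unit ball of $X^*$. Logarithms are to base $2$.

\begin{dfn}
For $f\in P$, $t\in\supp f$ and real $u\ge0$, put
\[
N_{f,t}(u)=-\log\big\|[\min\{u,t\},t]f\big\|,\qquad
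\Phi_{f,t}(u)=\inf_{0\le v\le u}\Big(N_{f,t}(v)+\frac{u-v}2\Big),
\]
and $\nu_{f,t}=N_{f,t}(0)$. The \emph{orbit} of $(f,t)$ is the sequence given by $u_0=-\log f(t)$ and $u_{j+1}=\Phi_{f,t}(u_j)$. Its set of values is denoted by $O_{f,t}$.
\end{dfn}

The function $N_{f,t}$ is nonnegative and nondecreasing, and its maximum is $u_0$. So $\Phi_{f,t}$ is nonnegative, nondecreasing, $\frac12$-Lipschitz and bounded by $u_0$. In particular the orbit is nonincreasing.

\begin{lem}\label{orbits}
Let $f,g\in P$ and $L\ge0$.
\begin{enumerate}
\item[(i)] If $|N_{f,t}-N_{g,t}|\le L$ everywhere, then corresponding terms of the orbits of $(f,t)$ and $(g,t)$ differ by at most $2L$.
\item[(ii)] If a term of the orbit of $(f,t)$ is at most $\min\supp f$, then all later terms equal $\nu_{f,t}$. If $\nu_{f,t}\le\min\supp f$, then the orbit converges to $\nu_{f,t}$.
\item[(iii)] If $E=\{t\in\supp f:\nu_{f,t}>L\}$, then $\|Ef\|\le2^{-L}$.
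\item[(iv)] If $E$ is the set of $t\in\supp f\cap\supp g$ such that $N_{f,t}(u)>N_{g,t}(u)+L$ for some $u$, then $\|Ef\|\le K2^{-L}$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the two orbits satisfy $|u_0-u_0'|\le L$ and $|u_{j+1}-u_{j+1}'|\le L+|u_j-u_j'|/2$. For (ii), note that the contraction $\Phi_{f,t}$ equals $\nu_{f,t}$ on $[0,\min\supp f]$. For (iii), apply the definition of $\nu_{f,t}$ at $t=\max E$.

In (iv), each $t\in E$ is the right end of an interval $I_t$ with $\|I_tf\|<2^{-L}\|I_tg\|$. Take $I_t$ for the largest $t\in E$, then for the largest element of $E$ not yet covered, and so on. The selected intervals are disjoint and cover $E$. Now apply Remark \ref{basic}(iii).
\end{proof}

\subsection{Vectors With Prescribed Orbits}
Let $(z_i)_i$ be a normalized block sequence with $z_i\ge0$. Choose $z_i^*\in P$, supported in $\supp z_i$, with $z_i^*(z_i)=1$. Then $\mu_i(E)=z_i^*(Ez_i)$ is a probability measure, and \eqref{concave} gives
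\begin{equation}\label{mu}
\|Ez_i\|^q\le q\mu_i(E).
\end{equation}
In particular $\supp z_i^*=\supp z_i$. A point $t\in\supp z_i$ is called \emph{$(R,R')$-regular} if $\nu_{z_i^*,t}\le R$ and $O_{z_i^*,t}\cap(R,R']=\emptyset$.

\begin{lem}\label{regular}
Let $k\in\N$. There are $R\in\N$ and a subsequence of $(z_i)_i$ with the following property. For every integer $R'>R$ and all large $i$ in the subsequence, the points that are not $(R,R')$-regular have $\mu_i$-measure at most $2^{-k}$.
\end{lem}

\begin{proof}
By Lemma \ref{orbits}(ii), $O_{z_i^*,t}$ has at most one point in $(\nu_{z_i^*,t},\min\supp z_i]$. Call it $\rho_i(t)$, and put $\rho_i(t)=\infty$ if there is none. Pass to a subsequence along which $h(R)=\lim_i\mu_i(\rho_i\le R)$ exists for all $R\in\N$. Choose $R\ge k+1$ with $h(R)>\sup h-2^{-k-1}$. Given $R'$, for large $i$ we have $\min\supp z_i\ge R'$ and $\mu_i(R<\rho_i\le R')<2^{-k-1}$. For such $i$, a point $t$ that is not regular satisfies $R<\rho_i(t)\le R'$ or $\nu_{z_i^*,t}>R$. By Lemma \ref{orbits}(iii), the latter points have measure at most $2^{-k-1}$.
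\end{proof}

\begin{lem}\label{typed}
Let $k\in\N$. There are a unit vector $y\ge0$ in the span of $(z_i)_i$, a functional $g\in P$ and a set $B\subset\N$ such that the following hold.
\begin{enumerate}
\item[(i)] $\supp y\subset\supp g$, $g(y)\ge1/2K$ and $g(By)\le3K2^{-k}$.
\item[(ii)] $\|Ey\|\le3Kq\,g(Ey)^{1/2q}$ for every $E\subset\N$.
\item[(iii)] For $t\in\supp g\setminus B$, the set $O_{g,t}$ meets $[k,2k]$ and is contained in $\{\nu_{g,t}\}\cup[k,\infty)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $R$ and a subsequence as in Lemma \ref{regular}. We construct successive functionals $g_1<g_2<\cdots$. Put $m_0=0$ and $m_r=\max\supp g_r$. At step $r$, first choose an integer $H_r\ge\max\{R,m_{r-1}+4k\}$. Then select vectors $z_i$ one at a time, as follows. Let $n_i$ be the largest point in the supports of all vectors selected before $z_i$, or $0$ if there are none, and put $R_i=n_i+4H_r$. We require that $z_i>R_i$, and that the set $B_i$ of its points that are not $(R,R_i)$-regular satisfies $\mu_i(B_i)\le2^{-k}$. Let $J_r$ denote the set of indices selected at step $r$. We stop as soon as
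\[
g_r=2^{k-H_r}\sum_{i\in J_r}z_i^*
\]
has norm greater than $1/2$. This happens by Theorem \ref{known}(iv), and then $\|g_r\|\le1$. For the same reason there is $n$ such that $g=2^{-k}\sum_{r\le n}g_r$ satisfies $1/2<\|g\|\le1$.

Let $B'$ be the union of the sets $B_i$, let $B''=\bigcup_{r\le n}\{t\in\supp g_r:\nu_{g_r,t}>k\}$, and put $B=B'\cup B''$. Let $Z$ be the span of the $z_i$ with $i\in J_1\cup\dots\cup J_n$. Let $y=\sum_ic_iz_i\ge0$ be a unit vector of $Z$ with $g(y)=\|g|_Z\|$.

We prove (i). For a unit vector $x$, the vector $x'=\sum_i\|(\supp z_i)x\|z_i\in Z$ satisfies $\|x'\|\le K$ and $g(x')\ge g(x)$. Hence $g(y)\ge1/2K$. Next, $g(B'y)\le2^{-k}g(y)$. Lemma \ref{orbits}(iii) gives $\|B''g_r\|\le2^{1-k}\|g_r\|$, so $\|B''g\|\le2K2^{-k}$ by Remark \ref{basic}(iii). This proves (i).

For (ii), let $\tau>0$ satisfy $\tau^2\ge g(Ey)$. Let $y'$ be the sum of those terms $c_iz_i$ for which $\mu_i(E)>\tau$. Then $\tau g(y')\le g(Ey)$, so $\|y'\|^q\le2Kq\tau$ by \eqref{concave}. By \eqref{mu} and block stability, $\|E(y-y')\|\le K(q\tau)^{1/q}$. Hence $\|Ey\|\le3Kq\tau^{1/q}$, and (ii) follows.

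For (iii), let $t\in\supp z_i\setminus B$ with $i\in J_r$. Write $H=H_r$, $N=N_{g,t}$ and $N'=N_{z_i^*,t}$, and let $(u_j)_j$ and $(u_j')_j$ be the corresponding orbits. For $u>n_i$ we have $N(u)=H+N'(u)$. For $u\le n_i$ we have $N'(u)=N'(0)\le R\le H$ and $0\le N(u)\le H+N'(0)$. So $|N-N'|\le H$ everywhere, and Lemma \ref{orbits}(i) gives $|u_j-u_j'|\le2H$ for all $j$.

The sequence $(u_j')_j$ avoids $(R,R_i]$ and converges to $N'(0)\le R$. Let $j$ be the first index with $u_j'\le R$. Then $u_j\le3H$. We check that $u_j\ge H$. This is clear if $j=0$. If $j\ge1$, then $u_{j-1}\ge R_i-2H=n_i+2H$. In the infimum that defines $u_j=\Phi_{g,t}(u_{j-1})$, we then have $N(v)\ge H$ for $v>n_i$ and $(u_{j-1}-v)/2\ge H$ for $v\le n_i$. Thus $H\le u_j\le3H$.

As $g_r>3H$, the function $N$ is constant on $(m_{r-1},3H]$, with value $k+\nu_{g_r,t}\in[k,2k]$. For $v\le m_{r-1}$ we have $(u_j-v)/2\ge2k$. Therefore $u_{j+1}=k+\nu_{g_r,t}\in[k,2k]$. The earlier terms of the orbit are at least $k$. Since $2k\le\min\supp g$, the later ones equal $\nu_{g,t}$ by Lemma \ref{orbits}(ii).
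\end{proof}

\begin{proof}[Proof of Theorem \ref{cotype}(ii)]
Fix $l\in\N$. For $f\in P$, let $E_f$ be the set of $t\in\supp f$ for which $O_{f,t}$ meets $[l,2l]$. Define
\[
p_l(x)=\sup_{f\in P}f(E_f|x|).
\]
This is a seminorm with $p_l\le\|\cdot\|$. Let $(z_i)_i$ be a normalized block sequence. Both $p_l(x)$ and $\|x\|$ depend only on $|x|$, so we may assume that $z_i\ge0$.

Lemma \ref{typed} with $k=l$ gives a unit vector $y$ in the span of $(z_i)_i$ with
\begin{equation}\label{large}
p_l(y)\ge g(y)-g(By)\ge\frac1{2K}-3K2^{-l}.
\end{equation}

Now take $y,g,B$ from Lemma \ref{typed} with $k=4l$, and let $f\in P$. Let $E_1$ be the set of Lemma \ref{orbits}(iv) for $L=l/4$, and let $E_2$ be the same set with $f$ and $g$ interchanged. Put $E=E_2\cup\{t\in\supp g:\nu_{g,t}>l/4\}\cup B$. Then
\[
\|E_1f\|\le K2^{-l/4}\qquad\text{and}\qquad g(Ey)\le5K2^{-l/4}.
\]
Let $t\in\supp f\cap\supp g$ lie outside $E_1\cup E$. Then $O_{g,t}\subset[0,l/4]\cup[4l,\infty)$. By Lemma \ref{orbits}(i), every point of $O_{f,t}$ is within $l/2$ of $O_{g,t}$, so $t\notin E_f$. It follows that $f(E_fy)\le\|E_1f\|+\|Ey\|$, and hence
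\begin{equation}\label{small}
p_l(y)\le K2^{-l/4}+3Kq\big(5K2^{-l/4}\big)^{1/2q}.
\end{equation}

By perturbation, every subspace of $X$ contains unit vectors that satisfy \eqref{large} and \eqref{small}, respectively, up to an arbitrarily small error. So the equivalent norms $p_l+l^{-1}\|\cdot\|$ distort $X$ by factors that tend to infinity with $l$.
\end{proof}

\section{The Characterization and Uniform Approximation}

We now combine the previous sections, and then translate the outcome into the language of \cite{AGLM}.

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ has $D$-bounded distortion and let $Y$ be a subspace. By Theorem \ref{known}(ii), $Y$ contains an unconditional basic sequence. Let $p$ be an equivalent norm on its span for which it is $1$-unconditional. By Lemma \ref{seminorm}, $p$ is $2D$-equivalent to the given norm on some block subspace. With the norm $p$, the closure of this block subspace has $2D^2$-bounded distortion. Theorem \ref{stable} and Remark \ref{basic}(ii) now yield a basic sequence in $Y$ that is $K$-block stable in the given norm, where $K$ depends only on $D$.

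Let $Z$ be the closed span of this sequence, and suppose that $Z$ does not contain $\ell_1$. If a subspace of $Z$ had finite cotype, then so would the closed span of a normalized block sequence in $Z$. By Theorem \ref{cotype}(ii) that span would be arbitrarily distortable, which is impossible in $X$. So no subspace of $Z$ has finite cotype.

Conversely, suppose that the condition holds with constant $K$. By Theorem \ref{known}(i), Theorem \ref{bounded} and Remark \ref{basic}(ii), there is a $D$, depending only on $K$, such that every subspace of $X$ contains a subspace of $D$-bounded distortion. Then $X$ has $D$-bounded distortion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
The space $\ell_1$ is minimal, so the first statement follows from Theorem \ref{main} and Proposition \ref{minimal}. The second one then follows from Theorem \ref{known}(iii).
\end{proof}

\subsection{Uniform Approximation of Operators}
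Property (ii) below strengthens the UALS-saturation of \cite{AGLM} in three ways. The range is arbitrary, the set $W$ need not be convex, and the approximation is assumed at only one vector of each subspace. Theorem \ref{main} thus determines all spaces that have it.

\begin{prop}\label{operators}
For a Banach space $X$ the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ has bounded distortion.
\item[(ii)] There is $C>0$ with the following property. Let $Y$ be a subspace of $X$, $E$ a Banach space, $A\in\mathcal L(Y,E)$, $W$ a compact subset of $\mathcal L(Y,E)$ and $\e>0$. Suppose that every subspace of $Y$ contains a unit vector $x$ with $\|Ax-Bx\|\le\e$ for some $B\in W$. Then $\|(A-B)|_Z\|\le C\e$ for some $B\in W$ and some subspace $Z$ of $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X$ have $D$-bounded distortion, let $B_1,\dots,B_n$ be an $\e$-net of $W$, and put $p_i(x)=\|(A-B_i)x\|$. Repeated use of Lemma \ref{seminorm} gives a subspace $Z$ of $Y$ with $p_i(u)\le Dp_i(v)+\e$ for all $i$ and all $u,v\in S_Z$. By assumption $p_i(x)\le2\e$ for some $i$ and some $x\in S_Z$. Hence $\|(A-B_i)|_Z\|\le(2D+1)\e$.

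Conversely, assume (ii) and let $p$ be an equivalent norm on a subspace $Y$. Put $m(Z)=\inf_{S_Z}p$, and choose a subspace $Y_1$ of $Y$ with $m(Z)<2m(Y_1)$ for all subspaces $Z$ of $Y$. Apply (ii) to the identity from $Y_1$ to $(Y_1,p)$, with $W=\{0\}$ and $\e=2m(Y_1)$. We get $m(Y_1)\le p\le2Cm(Y_1)$ on the unit sphere of a subspace.
\end{proof}

\subsection{Final Remarks}
We end with two comments on the scope of Theorem \ref{main} and a question.

\begin{rem}
Both parts of Theorem \ref{cotype} apply to spaces that contain neither $c_0$ nor any $\ell_p$. The bases of Tsirelson's original space $T^*$ and of its dual $T$ are block stable \cite{CJT}. No subspace of $T^*$ has finite cotype, whereas $T$ is reflexive and has finite cotype (see \cite{CS}). So $T^*$ falls under part (i), and $T$ falls under part (ii).
\end{rem}

\begin{rem}
Block stability cannot be replaced in Theorem \ref{main} by a condition on joint spreading models. In \cite{FR2} there is a strongly asymptotic $c_0$ space with an unconditional basis that is tight by support, and hence has no minimal subspace. Its joint spreading models generated by normalized block sequences are uniformly equivalent to the basis of $c_0$, and none of its subspaces has finite cotype. Yet, by Theorem \ref{dichotomy}, each of its subspaces contains an arbitrarily distortable one.
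\end{rem}

\begin{pr}
Suppose that the conclusion of Proposition \ref{operators}(ii) is known only when $W$ is convex and approximates $A$ within $\e$ at every unit vector of $Y$, as in \cite{AGLM}. Must $X$ contain a subspace of bounded distortion?
\end{pr}

\end{document}
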